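\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\G}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fT}{\mathfrak T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\et}{\text{\rm\'et}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\colim}{\operatornamewithlimits{colim}}

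\title{Comparison of Bloch's Complex and Sato's Complex on Regular Schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Bloch's cycle complex modulo $p^r$ is quasi-isomorphic to Sato's $p$-adic \'etale Tate twist, and to the syntomic complex, on every regular scheme flat and of finite type over a Dedekind domain of characteristic $0$. We assume nothing about the reduction, and use neither the Gersten Conjecture nor resolution of singularities. We also prove that the integral motivic cohomology of every regular local ring vanishes above the weight.
\end{abstract}

\maketitle

\section{Introduction}

For a semi-stable scheme $X$ of dimension $d$ over a Dedekind domain $D$, K.~Sato \cite{sato} constructed complexes of \'etale sheaves $\fT_r(n)_X$ satisfying arithmetic duality. He conjectured \cite[Conjecture 1.4.1]{sato} that they agree with Bloch's cycle complex $\Z^c_X/p^r(d-n)[-2d]$. For smooth $X$ this is a theorem of T.~Geisser \cite[Theorem 1.3]{geisser}. For semi-stable $X$, C.~Zhong \cite[Proposition 4.5, Theorem 1.3]{zhong} proved it after truncating the cycle complex at degree $n$, and removed the truncation assuming a Gersten injectivity conjecture $\cB(n)$. M.~Sakagaito \cite{sakagaito} settled a case of large weight. B.~Bhatt and A.~Mathew \cite{BM} described the syntomic complex $\Z/p^r(n)^{\rm syn}_X$ of any regular $X$ flat over $\Z$, and identified it with $\fT_r(n)_X$ in the semi-stable case.

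The main difficulty is to show that the cycle complex is acyclic above degree $n$. For general regular schemes one cannot count on Gersten injectivity: N.~Feld \cite{feld} showed that it fails for K-theory with finite coefficients. We prove the acyclicity by a different method, and obtain the following results.

\begin{thm}[Theorem \ref{thm:sato}]
Let $X$ be a regular scheme of pure dimension $d$, flat and of finite type over $D$. For every prime $p$, $r\ge1$ and $n\ge0$,
$$\fT_r(n)_X\cong \Z^c_X/p^r(d-n)[-2d]\cong\Z/p^r(n)^{\rm syn}_X,$$
$$\tau_{\le n}R\epsilon_*\fT_r(n)_X\cong\Z^c_X/p^r(d-n)^{\rm Zar}[-2d].$$
\end{thm}

Here $\fT_r(n)_X$ is defined by Sato's triangle (\ref{eq:sato}), which makes sense for any such $X$.

\begin{thm}[Theorem \ref{thm:integral}]
For every regular local ring $R$ we have $H^j(R,\Z(n))=0$ for $j>n$. If $R$ is essentially of finite type over $D$, then $CH^n(R,m)=0$ for $m<n$.
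\end{thm}

The main step is the following substitute for resolution of singularities.

\begin{thm}[Theorem \ref{thm:lift}]
Let $X$ be integral, flat and quasi-projective over $\Z_{(p)}$, let $\ell$ be a prime, and let $j\ge n$. After a modification of $X$, any given class in $H^j(X,\Z/\ell(n))$ is pulled back from a smooth quasi-projective $\Z_{(p)}$-scheme.
\end{thm}

To prove this, we embed a cofinal sequence of modifications of $X$ into smooth schemes with normal crossing divisors. The divisors define a filtration on cohomology. In the limit, each graded piece of the motivic cohomology of the modifications is a truncation of syntomic cohomology, and syntomic classes can be lifted by rigidity.

Now let $X$ be regular. We dominate the modification by a local complete intersection $Y$, so that the given class is the trace of its pull-back to $Y$. Residual intersections express this trace through global complete intersections. These lift to a smooth local ring, where Geisser's vanishing theorem applies.

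Along the way we need three auxiliary statements, which we prove in the form required. They are the hypothesis of Bachmann--Elmanto--Morrow \cite[\S8.1]{BEM} on valuation rings (due to T.~Bouis \cite{bouis} over a perfectoid base), the existence of complete intersection modifications, and absolute purity. We do not prove $\cB(n)$.

Section 2 treats valuation rings, and Section 3 proves the lifting theorem. Section 4 contains the trace argument and the vanishing with finite coefficients. In Section 5 we deduce the first two theorems above.

\section*{Terminology}

By $D$ we mean a Dedekind domain of characteristic $0$, with arbitrary residue fields. We fix primes $p$ and $\ell$, possibly equal, and put $V=\Z_{(p)}$. A \emph{modification} is a projective birational morphism of integral schemes. We write lci for local complete intersection, and $\epsilon$ for the map from the \'etale site to the Zariski site. The cycle complex $\Z^c_X$ and dimensions over $D$ are as in \cite{zhong}.

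Degrees are cohomological. Limits, tensor products and quotients of complexes are taken in derived $\infty$-categories. For a presheaf $F$ and a map $Y\to X$, the fiber of $F(X)\to F(Y)$ is $F(X,Y)$. We call $F$ \emph{finitary} if it commutes with filtered colimits of rings. Regular schemes are Noetherian of finite dimension.

\section{Comparison between a Valuation Ring and its Fraction Field}

\noindent\textit{Syntomic cohomology.}
For $n\ge0$ let $S(n)$ be syntomic cohomology modulo $\ell$ \cite[\S8.4]{BL}. It is a finitary \'etale sheaf, equal to $R\Gamma_\et(-,\mu_\ell^{\otimes n})$ when $\ell$ is invertible. For a ring $A$ there is a triangle
$$R\Gamma_\et(A,j_!\mu_\ell^{\otimes n})\to S(n)(A)\to S(n)(\hat A),$$
where $j$ is the inclusion of $\Spec A[1/\ell]$ and $\hat A$ is the $\ell$-completion. We use two properties.

\smallskip
(S1) \textit{If $(A,I)$ is a henselian pair, then $S(n)(A,A/I)$ lies in degrees $\le n$.}

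(S2) \textit{If $s\in A$ acts invertibly on an ideal $I$, then $S(n)(A,A/I)$ is unchanged by inverting $s$.}
\smallskip

For the outer terms of the triangle, (S1) is \cite{gabber} and \cite[Theorem 5.2]{AMMN}. For the first term, (S2) is Milnor excision for \'etale cohomology \cite{arc}. The last term is obtained by limits and extensions from shifts of $\wedge^aL_{A/\Z}/\ell$, through the Nygaard filtration \cite[\S5.5, \S7.4]{BL}. These satisfy (S2), because $s$ acts invertibly on $I$ and on $L_{(A/I)/A}$.

Let $T(n)$ and $Q(n)$ be the Nisnevich sheafifications of $\tau_{\le n}S(n)$ and $\tau_{>n}S(n)$. By (S1), the restriction of $Q(n)$ to small Nisnevich sites commutes with pull-back to closed subschemes.

\medskip
\noindent\textit{Motivic cohomology.}
We write $H^j(X,\Z(n))$ for the cohomology represented by the spectrum $H\Z$ of \cite{spitzweck,BEM}. It is zero for $n<0$. Let $E(n)$ be this theory modulo $\ell$, and put $H^{j,n}=H^jE(n)$. We recall the following facts.

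\smallskip
(E1) The cohomology represented by a motivic spectrum is a finitary $\A^1$-invariant cdh sheaf and satisfies Milnor excision \cite{cisinski,EHIK}.

(E2) On smooth schemes over $D$ or a field, $H\Z$ represents Bloch's complex \cite[\S7]{spitzweck}. So $H^j(-,\Z(n))$ vanishes on them for $j>2n$, and on their local rings for $j>n$ \cite[Corollary 4.4]{geisser}. The same holds modulo $\ell$.

(E3) There is a map of graded $E_\infty$-algebras $T\to E$, which is an isomorphism on smooth $V$-schemes. It is an isomorphism on henselian valuation rings of finite rank, provided that the cone of $S(n)(W)\to S(n)(W[1/\ell])$ lies in degrees $\ge n$ for all $n$ and all henselian valuation rings $W$ of characteristic $(0,\ell)$. See \cite[Theorem 1.1(9), \S1.3, \S1.4, Theorem 7.16, \S8]{BEM}.

(E4) If $\ell$ is invertible on $X$, the cone of $R\Gamma(X,\Z/\ell^r(n))\to R\Gamma_\et(X,\mu_{\ell^r}^{\otimes n})$ lies in degrees $>n$ \cite[Theorem 1.1(4)]{BEM}.

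\medskip
\noindent\textit{Valuation rings.}
We verify the hypothesis in (E3) by comparison with characteristic $\ell$, in the spirit of the close local fields of Krasner and Deligne.

\begin{lemma}\label{lem:close}
Let $W$ be a countable valuation ring of rank one and characteristic $(0,\ell)$. Let $z$ be a non-unit with $z^N\mid\ell$, where $N\ge2$. Then there are a valuation ring $W'$ flat over $\F_\ell[z]$ and an isomorphism of $\Z[z]$-algebras $W/z^N\cong W'/z^N$.
\end{lemma}

\begin{proof}
The ring $\bar W=W/z^N$ is flat over $\F_\ell[z]/z^N$. The relation $z^N$ defines a map $W/z[1]\to L_{\bar W/\F_\ell}\otimes W/z$. Let $M$ be its cone. By transitivity, $L_{(W/z)/\F_\ell}$ is the cone of $dz:W/z\to M$.

We claim that $M$ is a flat $W/z$-module. Extend $W$ to a valuation ring $C$ of the algebraic closure. Then $C/z^N$ is the quotient of the perfect ring $C^\flat$ by $(z^\flat)^N$. So its cotangent complex over $\F_\ell$ is free on the relation $z^N$, and therefore
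$$M\otimes C/z\cong L_{C/W}\otimes C/z[-1].$$
By \cite[Theorem 6.5.8]{GR}, $L_{C/W}=\Omega_{C/W}$. This module has Tor-dimension $\le1$, and it is $\ell$-divisible since every element of $C$ is an $\ell$-th power. Hence $M\otimes C/z$ is flat, and the claim follows by faithful flatness.

A countably presented flat module has projective dimension $\le1$. Thus $\operatorname{Ext}^2(L_{(W/z)/\F_\ell},W/z)=0$, and $\bar W$ lifts to a $z$-complete flat $\F_\ell[[z]]$-algebra $W'$. Every nonzero element of $W'$ is $z^ea$ with $a\notin(z)$. Such an $a$ divides $z$ modulo $z^N$, so it divides $z$. Of two such elements one divides the other modulo $z^N$, and hence in $W'$. So $W'$ is a valuation ring.
\end{proof}

\begin{prop}\label{prop:cone}
Let $W$ be a valuation ring of rank one, with residue characteristic $\ell$ and fraction field $K$. The cone of $S(n)(W)\to S(n)(K)$ lies in degrees $\ge n$.
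\end{prop}

\begin{proof}
Valuation rings of characteristic $\ell$ are Cartier smooth \cite[\S2]{KM}. For them $S(n)=R\Gamma_\et(-,\Omega^n_{\log})[-n]$ by \cite[Proposition 5.1]{LM}, and $\Omega^n_W$ is torsion free. This settles that case.

Let $K$ have characteristic $0$. We may assume it is countable. By \cite[Theorem 1.8]{BM} it suffices to show that $W$ is $F$-smooth, and by \cite[Theorem 4.15]{BM} we may assume $W$ is not discrete. Write $\Delta$ for prismatic cohomology. A quasisyntomic ring $A$ is $F$-smooth if, for all $i$:
\begin{enumerate}
\item the fiber $F_i(A)$ of $\mathcal N^i\Delta_A\to\overline\Delta_A\{i\}$ has $\ell$-complete Tor-amplitude in degrees $\ge i+2$;
\item the Nygaard filtration on $\overline\Delta_A\{i\}$ is complete.
\end{enumerate}
The ring $W$ is quasisyntomic by \cite[Theorem 6.5.8]{GR}. Put $N=\ell+1$, and let $z$ and $W'$ be as in Lemma \ref{lem:close}. Then $W'$ is $F$-smooth \cite[Proposition 4.14]{BM}.

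We claim that $F_i(A)/(\ell,z)$ and the filtered complex $\overline\Delta_A\{i\}/(\ell,z)$ are the same for $A=W$ and $A=W'$. By descent, it suffices to prove this for $A\otimes\Lambda$, naturally as $\Lambda$ runs through the \v Cech nerve of a perfectoid quasisyntomic cover of $\Z_\ell$. Let $\cA(A)$ denote either the filtered $A$-algebra $\overline\Delta_{A\otimes\Lambda}/\ell$, or the arrow of graded $A$-algebras
$$\bigoplus_i\mathcal N^i\Delta_{A\otimes\Lambda}/\ell\to\bigoplus_i\overline\Delta_{A\otimes\Lambda}\{i\}/\ell.$$
In the first case the twists come from invertible $\cA(\Z)$-modules. The Nygaard graded pieces of $\overline\Delta$ are $\mathcal N^j\Delta/\ell$, on which $A$ acts through Frobenius \cite[Construction 3.1]{BM}. Over a perfectoid ring, $\mathcal N^j\Delta$ is the $j$-th step of the conjugate filtration of $\overline\Delta$, whose graded pieces are shifts of the $\wedge^aL$. It follows that $\cA$ preserves derived pushouts.

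Put $B=\Z[z]$. We have $\cA(A[t^{\pm1/\ell^\infty}])=\cA(A)[t^{\pm1/\ell^\infty}]$. So the coaction $z\mapsto tz$ grades $\cA(B)$ and $\cA(B/z^N)$ by $\Z[1/\ell]_{\ge0}$. This is the evident grading, except on the Nygaard graded pieces of $\overline\Delta$, where the evident grading is divided by $\ell$. The $\wedge^aL_{B/\Z}$ are $B$ and $B\,dz$, and they agree with the $\wedge^aL_{(B/z^N)/\Z}$ in evident grading $<N$. Hence $\cA(B)/z$ is concentrated in gradings $[0,1]$, and $\cA(B)\to\cA(B/z^N)$ is an isomorphism in these gradings. Discarding the gradings $>1$ is compatible with tensor products, so $\cA(B)/z$ is an $\cA(B/z^N)$-module. Therefore
$$\cA(A)/z=\cA(A)\otimes_{\cA(B)}\cA(B)/z=\cA(A/z^N)\otimes_{\cA(B/z^N)}\cA(B)/z.$$
This proves the claim.

Since $z$ is nilpotent in $W/\ell$, the claim gives (2) for $W$. It also shows that $F_i(W)/(\ell,z)$ lies in degrees $\ge i+1$. As $z\mid\ell$, this complex has $F_i(W)/z[1]$ as a summand, so $F_i(W)/z$ lies in degrees $\ge i+2$. The value group is dense, so every finitely presented $W/\ell$-module is a finite extension of modules $W/z$ with $z^N\mid\ell$. This gives (1).
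\end{proof}

\begin{cor}\label{cor:TE}
The map $T\to E$ is an isomorphism on valuation rings of finite rank.
\end{cor}

\begin{proof}
By continuity, the hypothesis in (E3) can be checked on valuation rings $W$ of finite rank. By (S2), the cone for $W$ is a successive extension of the cones in Proposition \ref{prop:cone} for rank one subquotients of $W$. So $T\to E$ is an isomorphism on henselian valuation rings of finite rank. The corollary follows by Nisnevich hyperdescent \cite[\S3]{CM}.
\end{proof}

\begin{prop}\label{prop:free}
Let $W$ be a henselian valuation ring of rank one, with fraction field $K$, residue field $\kappa$ and value group $\Gamma$. Let $t_\lambda\in K^*$ lift an ordered basis of $\Gamma/\ell$. Then $H^{*,*}(W)$ injects into $H^{*,*}(K)$ and surjects onto $H^{*,*}(\kappa)$. The quotient $H^{*,*}(K)/H^{*,*}(W)$ is a free $H^{*,*}(\kappa)$-module on the symbols $\{t_{\lambda_1},\dots,t_{\lambda_a}\}$ with $a\ge1$ and $\lambda_1<\dots<\lambda_a$.
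\end{prop}

\begin{proof}
On all three rings $E(n)=\tau_{\le n}S(n)$. If $\ell$ is invertible in $W$, the cohomology of the inertia group is the exterior algebra on $\Gamma/\ell$, and the Hochschild--Serre spectral sequence gives the result.

Let $\kappa$ have characteristic $\ell$. Then $H^{*,*}(\kappa)=K^M_*(\kappa)/\ell$ by \cite{GL}. By Proposition \ref{prop:cone}, $H^{j,n}(W)\to H^{j,n}(K)$ is bijective for $j<n$ and injective for $j=n$. Moreover $H^{n,n}(K)=K_n^M(K)/\ell$, and $H^{n,n}(W)$ is generated by symbols of units \cite[Theorem 3.1]{LM}. The quotient of $K^M_*(K)/\ell$ by the ideal generated by $1+\fm$ is free over $K^M_*(\kappa)/\ell$ on the stated symbols together with $1$ \cite[\S2]{wadsworth}.

It remains to see that this ideal is spanned by symbols of units. By induction on the number of non-unit entries, it suffices to show that $\{1-e,x\}$, for $0\ne e\in\fm$ and $x\in K^*$, is a sum of symbols in $\{1+\fm,W^*\}$. Since the rank is one, we may assume $e=xy$ with $x\in\fm$ and $y\in W$. If $y$ is a unit, the symbol is $-\{1-e,y\}$. Otherwise the Steinberg relation for $(1-x)/(1-xy)$ gives
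$$\{1-xy,x\}=\Big\{\frac{1-x}{1-xy},\frac{1-y}{1-xy}\Big\}.\qedhere$$
\end{proof}

\section{Comparison between Modifications and Smooth Schemes}

In this section $X$ is integral, flat and quasi-projective over $V$.

\begin{thm}\label{thm:lift}
Let $\alpha\in H^{j,n}(X)$ with $j\ge n$. There are a modification $f:Y\to X$, a morphism $\phi:Y\to P$ to a connected smooth quasi-projective $V$-scheme, and $\beta\in H^{j,n}(P)$ such that $f^*\alpha=\phi^*\beta$.
\end{thm}

\noindent\textit{Frames.}
A \emph{frame} consists of a connected smooth quasi-projective $V$-scheme $P$, a relative strict normal crossing divisor $\partial\subset P$, and a closed subscheme $Y\not\subset\partial$ which is a modification of $X$. A \emph{refinement} is a map $g:P'\to P$ of frames with $g^{-1}\partial\subset\partial'$, inducing an $X$-morphism $Y'\to Y$. A \emph{boundary divisor} is an effective divisor supported on $\partial$. A \emph{stratum} is an intersection of components of $\partial$, the empty intersection being $P$. Let $M$ be the Zariski sheaf of rational functions on $P$ invertible off $\partial$, and put $\bar M=M/\cO^*$.

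\begin{lemma}\label{lem:tower}
There is a sequence of refinements $\cdots\to P_1\to P_0$ such that, for each $r$:

{\rm(a)} every nonzero ideal of $\cO_{Y_r}$ generates, on some $Y_s$, the ideal cut out by a boundary divisor;

{\rm(b)} given two boundary divisors on $P_r$, locally on some $P_s$ one of their pull-backs contains the other;

{\rm(c)} if $P'\to P_r$ is smooth and quasi-projective with a section over $Y_r$, then some $P_s\to P_r$ factors through $P'$, compatibly with the section.
\end{lemma}

\begin{proof}
Start from an embedding of $Y_0=X$ in an open subscheme of a projective space. Each frame poses countably many problems, and these can be pulled back to any refinement. By a diagonal argument it suffices to solve one problem.

For (a), choose a line bundle $L$ on $P$ and nonzero sections $G_0,\dots,G_k$ generating the twist of the ideal by $L$. They embed $Y$ in the total space of $L^{\oplus(k+1)}$. Add the coordinate hyperplanes to the boundary and blow up the zero section. For (b), repeatedly blow up intersections of two boundary components \cite{goward}. In both cases replace $Y$ by its strict transform. For (c), take the component of $P'$ containing $Y$.
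\end{proof}

Fix such a sequence. By (a), $\cY=\lim Y_r$ is the Riemann--Zariski space of $X$. It is a spectral space of finite dimension, so isomorphisms of sheaves on it, or on a closed subset, are detected on stalks \cite[\S3]{CM}. For $v\in\cY$, let $\cO_v$, $\fm_v$, $k(v)$ and $\Gamma_v$ be the valuation ring, maximal ideal, residue field and value group. The map
\begin{equation}\label{eq:gamma}
\colim_r\bar M_{r,v}\to\Gamma_v
\end{equation}
is surjective by (a) and injective by (b).

Let $P_r(v)$ be the smallest stratum containing the center of $v$, and put $Y_r(v)=Y_r\times_{P_r}P_r(v)$. Then
\begin{equation}\label{eq:closure}
\lim_rY_r(v)=\overline{\{v\}},\quad\text{with local rings }\cO_w/\fm_v.
\end{equation}
Indeed, by (a), a function vanishing at $v$ eventually becomes divisible by the equation of a boundary component through $v$.

For a closed subset $Z$, let $\F_Z$ be the constant Zariski sheaf $\F_\ell$ on $Z$.

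\begin{lemma}\label{lem:partition}
Let $F_r$ be additive functors from Zariski sheaves of $\F_\ell$-modules on $P_r$ to abelian groups, with natural maps $F_r(G)\to F_{r+1}(g^{-1}G)$. Let $G_r$ be finite sums of sheaves $\F_Z$ with $Z$ a stratum, and let maps $g^{-1}G_r\to G_{r+1}$ be given. If $\colim F_r(\F_{P_r(v)})=0$ for all $v\in\cY$, then $\colim F_r(G_r)=0$.
\end{lemma}

\begin{proof}
Take $c\in F_r(\F_Z)$ for a summand $\F_Z$ of $G_r$. If $Z=P_r$, apply the hypothesis to the generic point of $\cY$. Otherwise, for each $v$ centered on $Z$, the class $c$ restricts to zero on some $P_s(v)$. The constructible topology of $\cY$ is compact. So for some $g:P_s\to P_r$ there are finitely many preimages of strata $Z_t\subset g^{-1}Z$, covering $g^{-1}Z\cap Y_s$, on which $c$ restricts to zero.

By (b) we may assume that $g^{-1}Z$ and the $Z_t$ are the supports of boundary divisors $A$ and $A_t$. For large $e$ we have $A\le e\sum A_t$ on $Y_s$. By (b) we may assume this holds near $Y_s$, and by (c) on all of $P_s$. Then $g^{-1}Z=\bigcup Z_t$.

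Now $G_s$ is a sum of sheaves $\F_{Z'}$ with $Z'$ irreducible. A nonzero map $\F_{g^{-1}Z}\to\F_{Z'}$ forces $Z'\subset Z_t$ for some $t$, and is then a multiple of the restriction. Hence $c$ dies in $F_s(G_s)$.
\end{proof}

\noindent\textit{Global rigidity.}
The next lemma globalizes (S1). It is modeled on the dilation argument in Quillen's patching theorem.

\begin{lemma}\label{lem:dilate}
Let $(P,\partial,Y)$ be a frame, and let $Z$ be $P$ or a boundary divisor. For a $P$-scheme $Y'$ put $F(Y')=S(m)(Y'\times_PZ)$. If $j>m$, each $c\in H^jF(P,Y)$ dies in $H^jF(P',Y)$ for some smooth affine morphism $P'\to P$ with a section over $Y$.
\end{lemma}

\begin{proof}
Cover $P$ by affine opens $U_k=\{s_k\ne0\}$, $1\le k\le e$, all meeting $Y$, where the $s_k$ are sections of an ample line bundle. We construct closed immersions $Y=Y^0\subset\dots\subset Y^e$ of schemes affine and of finite type over $P$ such that:
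\begin{itemize}
\item $Y^k\to P$ is smooth over $U_1\cup\dots\cup U_k$;
\item the $s_i$, and the equation of $Z$ if $Z\ne P$, are nonzerodivisors on $Y^k$;
\item $c$ dies in $H^jF(Y^k,Y)$.
\end{itemize}
Then $P'=Y^e$ will do.

Embed $Y^{k-1}$ in a vector bundle $B\to P$, with ideal $\cI$, and put $s=s_k$. The dilatations $B_a=\Spec\cO_B[\cI/s^a]$ are integral, contain $Y^{k-1}$, and equal $B$ over $U_k$. They are also smooth over $U_1\cup\dots\cup U_{k-1}$, because there $Y^{k-1}\subset B$ is \'etale locally a linear inclusion of affine spaces over $P$. Their limit $B_\infty=\Spec(\cO_B+\cI[1/s])$ is obtained by gluing $Y^{k-1}$ and $B|_{U_k}$ along $Y^{k-1}|_{U_k}$.

Let $\tilde U\to B|_{U_k}$ be an affine \'etale map which is an isomorphism over $Y^{k-1}|_{U_k}$. Gluing $Y^{k-1}$ to $\tilde U$ gives an affine \'etale $B_\infty$-scheme $Y^+$, by Milnor patching \cite{ferrand}. The ideal of $Y^{k-1}$ in $Y^+$ is uniquely $s$-divisible. By the nonzerodivisor condition, this remains true after base change to $Z$. So (S2) and Zariski descent give
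$$F(Y^+,Y^{k-1})=F(\tilde U,Y^{k-1}|_{U_k}).$$
The image of $c$ in $H^jF(Y^+,Y)$ comes from this complex. By (S1) it vanishes for a suitable $\tilde U$. For large $a$, the scheme $Y^+$, its closed subscheme $Y^{k-1}$ and this vanishing descend to an affine \'etale $B_a$-scheme. We take that scheme as $Y^k$.
\end{proof}

\noindent\textit{Cohomology with coefficients.}
On a frame $P$, let $\cE$ be the Zariski sheaf of graded algebras $\bigoplus_{n\ge0}E(n)=\bigoplus_{n\ge0}T(n)$. Its part of weight $0$ is $\F_\ell$. We consider graded $\cE$-modules $\Psi$ in weights $\ge0$, and put $\bar\Psi=\Psi\otimes_\cE\F_\ell$. Write $\langle a\rangle$ for raising weights by $a$. Successively taking the cone of the map from the free module on the lowest weight gives a functorial increasing filtration of $\Psi$, with graded pieces
\begin{equation}\label{eq:weight}
\cE\langle a\rangle\otimes\bar\Psi_a,\qquad a\ge0.
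\end{equation}

Let $\rho$ be the symmetric monoidal functor from Zariski sheaves of spectra on $P$ to motivic spectra over $P$. The graded algebra $\mathbf E=\bigoplus_{n\ge0}H\Z/\ell(n)$ receives a map from $\rho\cE$. For a $P$-scheme $Y'$, let $E(Y';\Psi)$ be its cohomology with coefficients in $\mathbf E\otimes_{\rho\cE}\rho\Psi$. Pulling $\cE$ and $\Psi$ back to $Y'$, put
$$Q(Y';\Psi)=R\Gamma_{\rm Nis}(Y',Q\otimes_\cE\Psi).$$
The maps $Q\to T[1]\to E[1]$ induce a map $Q(Y';\Psi)\to E(Y';\Psi)[1]$. Call its fiber $S'(Y';\Psi)$. We obtain a triangle of graded complexes
\begin{equation}\label{eq:triangle}
E(Y';\Psi)\to S'(Y';\Psi)\to Q(Y';\Psi).
\end{equation}
It is exact in $\Psi$, and natural in $Y'$ and in the frame. In weight $n$, only the pieces (\ref{eq:weight}) with $a\le n$ contribute.

For $Z\subset P$ closed, each of these three functors satisfies
\begin{equation}\label{eq:restrict}
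F(Y';\Psi\otimes\F_Z)=F(Y'\times_PZ;\Psi).
\end{equation}
For $E$ this is the localization theorem for motivic spectra, and for $Q$ it follows from (S1). Finally, there is a map $S(Y')\to S'(Y';\cE)$ whose cone is that of $T(Y')\to E(Y')$.

We now adjoin to $\cE$ the symbols of sections of $M$. For a lattice $N$ put $C(N)=\bigoplus_nE(n)(\Spec V[N])$. It is free over $C(0)$ on the products of distinct symbols from a basis of $N$. Extend $C$ to all abelian groups by left Kan extension. It takes direct sums to tensor products over $C(0)$, and pull-back gives a map $C(\cO^*)\to\cE$. Define a sheaf of $\cE$-algebras
$$J=\cE\otimes_{C(\cO^*)}C(M).$$
It is functorial for refinements. A section $x$ of $M$ has a symbol $\{x\}$ in $J$, of degree and weight $1$, which is the usual one if $x$ is a unit. On stalks $M\cong\cO^*\oplus\bar M$. So the stalks of $J$ are free over those of $\cE$, and symbols give
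$$\bar J_a=\wedge^a(\bar M/\ell)[-a].$$

Let $\Phi$ be the fiber of $\cE\to J$. The tower $\cdots\to\Phi^{\otimes2}\to\Phi\to\cE$ has graded pieces $\Psi^k=\Phi^{\otimes k}\otimes J$. For both $\Phi^{\otimes k}$ and $\Psi^k$, the pieces (\ref{eq:weight}) have the form
\begin{equation}\label{eq:pieces}
\cE\langle a\rangle\otimes G[-a-k],\qquad a\ge k.
\end{equation}
Here $G$ is a sum of tensor products of exterior powers of $\bar M/\ell$. In particular it is a finite sum of sheaves $\F_Z$ with $Z$ a stratum.

\begin{lemma}\label{lem:relative}
In weight $n$, the complex $\colim S'(P_r,Y_r;\Psi_r^k)$ lies in degrees $\le n+k$, and $\colim S'(P_r,Y_r;\cE)$ lies in degrees $\le n$.
\end{lemma}

\begin{proof}
By (\ref{eq:pieces}), Lemma \ref{lem:partition} and (\ref{eq:restrict}), it suffices to show that for each $v$ the weight $m$ part of $\colim S'(P_r(v),Y_r(v);\cE)$ lies in degrees $\le m$. We may replace $S'$ by $S$. For $P_r(v)$ this holds by smoothness, and for the limit of the $Y_r(v)$ by (\ref{eq:closure}) and Corollary \ref{cor:TE}.

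By (b), the scheme-theoretic preimage of $P_r(v)$ in some $P_s$ is $P_s$ or a boundary divisor. Lemma \ref{lem:dilate} and (c) show that any class of degree $>m$ dies on its preimage in a later $P_{s'}$. That preimage contains $P_{s'}(v)$.
\end{proof}

\begin{lemma}\label{lem:absolute}
In weight $n$, the complex $\colim E(Y_r;\Psi_r^k)$ lies in degrees $\le n+k$.
\end{lemma}

\begin{proof}
Filter the factor $\Phi^{\otimes k}$ by (\ref{eq:pieces}). As before, it suffices to show that the weight $m$ part of $\colim E(Y_r(v);J_r)$ lies in degrees $\le m$. Write $E(-;J)=\colim E(-;J_r)$. By (\ref{eq:closure}), we are computing the global sections of a sheaf on $\overline{\{v\}}$ with stalks $E(\cO_w/\fm_v;J)$. Its generic stalk in weight $m$ is a sum of complexes $E(m-a)(k(v))[-a]$, and so lies in degrees $\le m$. It is therefore enough to show that all generization maps are isomorphisms.

Let $w'\in\overline{\{v\}}$ be the immediate generization of $w$. Let $W$ be the henselization of $\cO_w/\fm_{w'}$, with fraction field $K$, residue field $\kappa$ and value group $\Gamma$. By Milnor and Nisnevich excision, we must show that $E(W;J)\cong E(K;J)$.

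There is an exact sequence $0\to\Gamma\to\Gamma_w\to\Gamma_{w'}\to0$ of torsion free groups. Using (\ref{eq:gamma}), choose $t_\lambda,s_\mu\in\colim M_{r,w}$ so that the values of the $t_\lambda$ lie in $\Gamma$ and form a basis of $\Gamma/\ell$, while the $s_\mu$ give a basis of $\Gamma_{w'}/\ell$. Let $\mathbf J$ be the $\mathbf E$-module over $W$ representing $E(-;J)$. Over $K$ it is free on the products of distinct $\{s_\mu\}$. Over $\kappa$ it is free on the products of distinct $\{t_\lambda\}$ and $\{s_\mu\}$.

Let $\mathbf J_0\to\mathbf J$ be the map from the free $\mathbf E$-module on the products of distinct $\{s_\mu\}$. Its cone is supported at the closed point. Consider
$$\mathbf J_0(W)\to\mathbf J(W)\to\mathbf J(K)=\mathbf J_0(K).$$
The cohomology of the cone of the first map is free over $H^{*,*}(\kappa)$ on the products involving at least one $\{t_\lambda\}$. Over $K$, the class $\{t_\lambda\}$ is the symbol of the image of $t_\lambda$ in $K^*$. So by Proposition \ref{prop:free} the cone of the composite has the same description. The map between the two cones is $H^{*,*}(W)$-linear and matches the bases. Since $H^{*,*}(W)$ surjects onto $H^{*,*}(\kappa)$, it is an isomorphism. Hence $\mathbf J(W)\cong\mathbf J(K)$.
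\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:lift}]
Work in weight $n$. Let $E_P$ be the complex $\colim E(P_r;\cE)$, with the finite decreasing filtration defined by the $\Phi_r^{\otimes k}$. Define $E_Y$, $S'_P$ and $S'_Y$ in the same way. For a filtered complex $F$, let $\tau F\to F$ be the truncation for the Beilinson t-structure \cite[Theorem 5.4]{BMS} with $\gr^k\tau F=\tau_{\le n+k}\gr^kF$.

By (\ref{eq:pieces}), $Q(-;\Psi^k)$ lies in degrees $>n+k$. So (\ref{eq:triangle}) gives $\tau E_P\cong\tau S'_P$ and $\tau E_Y\cong\tau S'_Y$. Lemma \ref{lem:absolute} gives $\tau E_Y\cong E_Y$. The first part of Lemma \ref{lem:relative} gives $S'_P/\tau S'_P\cong S'_Y/\tau S'_Y$. Forgetting the filtrations, we get a triangle
$$\colim S'(P_r,Y_r;\cE)\to\tau E_P\to E_Y.$$
Its first term lies in degrees $\le n$, by the second part of Lemma \ref{lem:relative}. Its second map factors through $E_P$. Therefore $\colim H^{j,n}(P_r)\to\colim H^{j,n}(Y_r)$ is surjective for $j\ge n$.
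\end{proof}

\section{Comparison between Regular Schemes and Smooth Schemes}

\noindent\textit{Complete intersection modifications.}
The following construction combines MacLane's key polynomials \cite{maclane} with tropical compactification \cite{tevelev}. Related ideas appear in Teissier's work \cite{teissier}, and Popescu \cite{popescuci} approximates single valuation rings by complete intersections.

Let $L/\Q$ be finitely generated, of transcendence degree $d$. Let $x_0=p,x_1,\dots,x_m\in L^*$ generate $L$. A \emph{presentation} is a list of $m-d$ Laurent polynomials, whose nonzero coefficients lie in $V^*$, which together with $X_0-p$ generate the kernel of $V[X_0^{\pm1},\dots,X_m^{\pm1}]\to L$. Let $w$ be a valuation of $L$ with $w(p)>0$. The \emph{initial form} of such a polynomial is the reduction modulo $p$ of the sum of its terms of least value.

\begin{lemma}\label{lem:key}
Let $\Sigma\subset L^*$ be finite. One can choose the $x_i$ and finitely many presentations with the following properties. Every element of $\Sigma$ is a unit of $V$ times a Laurent monomial in the $x_i$. For every $w$ with $w(p)>0$, the initial forms of one of the presentations define a subscheme of dimension $\le d+1$ in $\G_{m,\F_p}^{m+1}$.
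\end{lemma}

\begin{proof}
For $L=\Q$ take $m=0$. We pass from $L$ to $L(t)\ne L$. Choose a finite set $\cB\subset L[u]$ of monic nonconstant polynomials, containing $u$, such that every element of $\Sigma$ is $cA(t)/A'(t)$ with $c\in L^*$ and $A,A'\in\cB\cup\{1\}$. If $t$ is algebraic, we require that $\cB$ consist of its minimal polynomial $\mu$ and polynomials of lower degree.

For distinct $A,B\in\cB$ with $\deg B\le\deg A$, write $A=\sum a_iB^i$ with $\deg a_i<\deg B$. Enlarge $\cB$ so that every $a_i$ lies in $L\cdot(\cB\cup\{1\})$. This stops after finitely many steps, since a pair only produces polynomials of degree smaller than both. Apply the induction hypothesis to all the nonzero constants in $L$ which have occurred.

Add the generators $A(t)$, with variables $X_A$, for $A\ne\mu$, and put $X_\mu=0$. Each expansion gives a relation
$$f_{A,B}=X_A-\sum_ia_iX_B^i.$$
Here each nonzero $a_i$ is written as a unit times a monomial in the old variables and those of degree $<\deg B$.

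Given $w$, take a suitable presentation for $L$. Then go through the degrees occurring in $\cB$ in increasing order, keeping track of a key polynomial $C$. In each degree, let $B$ be an element with $w(B(t))$ maximal.
\begin{itemize}
\item In degree one, put $C=B$. In higher degree, add the relation $f_{B,C}$, and replace $C$ by $B$ if $X_B$ does not occur in its initial form.
\item For each other $A$ of this degree, add $f_{A,B}$. The variable $X_A$ occurs in its initial form, because $w(A(t))\le w(B(t))$.
\end{itemize}

We have added $|\cB|-1$ relations. They express every $X_A$ as a polynomial in the chosen variable of degree one, and in the algebraic case they impose the monic equation $\mu$ on that variable. So we have a presentation, and only finitely many arise in this way.

Consider a zero of the initial forms, and let $k$ be the field generated by its old coordinates. We claim that, at each stage, the coordinates treated so far are algebraic over $k(X_C)$, and those of degree $<\deg C$ are algebraic over $k$. Indeed, if the new variable occurs in the initial form of its relation, it is determined by earlier ones. Otherwise that form is a nonzero polynomial in $X_C$ with coefficients algebraic over $k$. Then all earlier coordinates are algebraic over $k$, and the claim holds for the new key. For $B=\mu$ we are always in the second case. So the dimension grows by at most $1$ if $t$ is transcendental, and does not grow if $t$ is algebraic.
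\end{proof}

\begin{prop}\label{prop:lci}
Every integral, flat, quasi-projective $V$-scheme $Y$ has a modification which is lci.
\end{prop}

\begin{proof}
We may assume $Y$ is projective. Apply Lemma \ref{lem:key} to its function field $L$ and the ratios of its nonzero homogeneous coordinates. Consider the following characters of $\G_m^{m+1}$: the character $X_0$, the monomials giving these ratios, and the ratios of two monomials of any one of our relations. Choose a smooth projective toric $V$-scheme $\Pi$ such that, at each point, each of these characters or its inverse is regular. The closure $Y'$ of $\Spec L$ in $\Pi$ is a modification of $Y$.

Let $y\in Y'$ be a closed point, lying in an orbit $O$ of codimension $c$. Choose a valuation $w$ of $L$ centered at $y$, and the corresponding presentation. Divide each relation by one of its monomials of least value. All the resulting monomials are regular at $y$. Those of value zero are characters of $O$, and the others, like $X_0$, vanish on $O$.

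Let $Z$ be defined near $y$ by these $m-d$ functions and $X_0-p$. Then $Z\cap O$ lies over $\F_p$, and its preimage under $\G_{m,\F_p}^{m+1}\to O_{\F_p}$ is cut out by the initial forms. So $\dim Z\cap O\le d+1-c$. As $\dim\cO_{\Pi,y}=m+2$, the equations of $Z$ and the $c$ equations of $O$ form a regular sequence. Thus $Z$ is a complete intersection at $y$, and is the schematic closure of its intersection with the torus. Hence $Z=Y'$ at $y$.
\end{proof}

\noindent\textit{Purity.}
We use the Gysin maps for lci morphisms of \cite{DJK}. They satisfy the projection formula, and are compatible with composition and Tor-independent base change. If $X$ is regular and $f:Y\to X$ is a modification with $Y$ lci, then $f$ is an lci morphism. The class $f_*1\in H^{0,0}(X)=\F_\ell$ is generically $1$, so
\begin{equation}\label{eq:trace}
f_*f^*=\mathrm{id}.
\end{equation}
We also use Popescu's theorem \cite{popescu}: every regular local ring is a filtered colimit of regular local rings essentially of finite type over $\Z$. The next proof uses the deformation to the normal cone, as in Gabber's construction of Gysin maps.

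\begin{prop}\label{prop:purity}
For a closed immersion $Z\subset X$ of regular schemes, of codimension $c$, the Gysin map $H^{j-2c}(Z,\Z(n-c))\to H^j_Z(X,\Z(n))$ is an isomorphism.
\end{prop}

\begin{proof}
Rationally this is \cite[Theorem 14.4.1]{CD}, so we work modulo $\ell$. The question is local. By induction on $c$, Popescu's theorem and continuity, it suffices to treat $X$ quasi-projective over $V$ and $Z$ a divisor $\{x=0\}$.

Every regular quasi-projective $V$-scheme has $H^{j,n}=0$ for $j>2n$. Indeed, its components are smooth over $\F_p$ or flat over $V$. In the flat case use Theorem \ref{thm:lift}, Proposition \ref{prop:lci}, (\ref{eq:trace}) and (E2). For $C\subset Z$ closed, let $B_C^j(X,Z)$ be the cohomology with supports in $C$ of the cone of the Gysin map. It follows that $B^j_C(X,Z)=0$ for $j>2n+1$, for all triples $(X,Z,C)$.

Let $\cX=\{xv=tu\}\subset X\times\A^1_t\times\PP^1_{[u:v]}$ be the blow-up of $X\times\A^1$ along $Z\times0$. It contains $\cZ=\{u=0\}=Z\times\A^1$, with complement isomorphic to $X\times\A^1$. Homotopy invariance and cdh descent give
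$$E_\cZ(\cX)\cong E(\cX)/E(X)\cong E(\PP^1_Z)/E(Z)\cong E_{\{u=0\}}(\PP_Z^1).$$
The composite is restriction, which is compatible with Gysin maps. So the Gysin map for $\cZ\subset\cX$ is an isomorphism on global sections.

Let $\cX'=\{v\ne0\}$, a regular scheme in which $\cZ$ is a principal divisor. Applying the above to $X$ and to $X-C$, we get $B^*_{C\times\A^1}(\cX',\cZ)=0$. Localization at $t=0$ now gives
$$B^j_{C\times\G_m}(X\times\G_m,Z\times\G_m)\cong B^{j+1}_{C\times0}(\cX',\cZ).$$
The left side has $B_C^j(X,Z)$ as a summand. By descending induction on $j$, over all triples at once, all these groups vanish.
\end{proof}

Let $R$ be a regular local ring essentially of finite type over $D$. Write it as a quotient of an essentially smooth local $D$-algebra. Proposition \ref{prop:purity}, (E2) and Levine's localization theorem \cite{levine} give
\begin{equation}\label{eq:chow}
H^j(R,\Z(n))\cong CH^n(R,2n-j),
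\end{equation}
and likewise with finite coefficients.

\medskip
\noindent\textit{A moving lemma.}
Let $R'\to R$ be a surjection of regular local $V$-algebras, with infinite residue field $\kappa$ of characteristic $p$. Let $P$ be smooth and quasi-projective over $V$, of relative dimension $N\ge1$, with projective closure $\bar P$. For a closed subset $C\subset P_R$ proper over $R$, there is a push-forward
$$\pi_*:H_C^{j+2N,n+N}(P_R)\to H^{j,n}(R),$$
compatible with base change.

Let $Z\subset P$ be closed and let $\beta\in H_Z^{j,n}(P)$. Let $Y\subset P_R$ be a locally closed regular immersion of codimension $N$ such that $Y\cap Z_R$ is proper over $R$. Put $\tr_Y\beta=\pi_*(\beta\cup[Y])$. Bars will denote closures in $\bar P$ or $\bar P_R$. The following is a form of Chow's moving lemma, proved by residual intersection as in \cite[Chapter 9]{fulton}.

\begin{lemma}\label{lem:move}
The class $\tr_Y\beta$ comes from $H^{j,n}(R')$ in each of the following cases:

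{\rm(a)} $\dim\bar Z_\kappa<N$ and $\bar Y\cap\bar Z_R\subset Y$;

{\rm(b)} $R'$ is henselian.
\end{lemma}

\begin{proof}
We use induction on the dimension $s$ of $\Sigma=(Y\cap Z_R)_\kappa$. If $\Sigma$ is empty, the class is zero.

Let $U=P_R-(\bar Y-Y)$. Choose forms $G_0,\dots,G_k$ over $R$, of one degree, generating the ideal of $\bar Y$. They embed the blow-up $q:\tilde P\to\bar P_R$ of $\bar Y$ into $\bar P_R\times\PP^k$. The scheme $q^{-1}U$ is lci, and $q^{-1}Y$ is a $\PP^{N-1}$-bundle over $Y$. Choose linear forms $\lambda_1,\dots,\lambda_N$ on $\PP^k_R$ which form a regular sequence on $q^{-1}U$, and whose zero locus
\begin{enumerate}
\item meets $q^{-1}\Sigma$ in dimension $<s$;
\item meets $\bar Z_\kappa-\bar Y$ in a finite set, which is empty in case (a);
\item misses the fibers of $q$ over the generic points of $Y$.
\end{enumerate}
Each $\lambda_i$ in turn has to be nonzero at finitely many points. This is possible because $\kappa$ is infinite, so that $R^{k+1}$ is not a finite union of proper submodules.

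Put $F_i=\lambda_i(G)$, and lift these to forms $F'_i$ over $R'$. By (2) and properness, $\Sigma$ is open and closed in the closed fiber of $\{F'=0\}\cap\bar Z_{R'}$. In case (a) it is the whole fiber. So in both cases it is the closed fiber of an open and closed subscheme $C'$. By properness, $C'\subset P_{R'}$, and $C=C'_R$ satisfies $Y\cap Z_R\subset C\subset U$. Shrink $U$ around $C$ so that $\{F=0\}\cap Z_R\cap U=C$.

Let $Y_1=\{\lambda=0\}\cap q^{-1}U$, and let $\operatorname{th}(F)$ be the product of the classes with support of the sections $F_i$. Then
$$\operatorname{th}(F)=[Y]+q_*[Y_1]\quad\text{in }H^{2N,N}_{\{F=0\}}(U).$$
Indeed, this holds off $Y$, where $q$ is an isomorphism. It holds at the generic points of $Y$, where by (3) the $F_i$ generate the ideal of $Y$ and $q_*[Y_1]$ vanishes. So the difference is supported in codimension $>N$, and it is zero by Proposition \ref{prop:purity}. Therefore
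$$\tr_Y\beta=\pi_*(\beta\cup\operatorname{th}(F)|_U)-\tr_{Y_1}\beta,$$
where the last term is formed for $P\times\PP^k$ and $Z\times\PP^k$.

The first term lifts to $R'$: push forward the part of $\beta\cup\operatorname{th}(F')$ supported on $C'$. For the second, $Y_1\cap(Z\times\PP^k)_R$ is closed in $q^{-1}C$, hence proper, and by (1) its closed fiber has dimension $<s$. In case (a), $\bar Y_1\cap(\bar Z\times\PP^k)_R$ lies over $C\subset U$, so it is contained in $Y_1$. Thus the induction hypothesis applies.
\end{proof}

\begin{thm}\label{thm:finite}
Let $R$ be a regular local ring. Then $H^j(R,\Z/\ell^r(n))=0$ for $j>n$. If $R$ is strictly henselian, then $H^n(R,\Z/\ell^r(n))$ is generated by symbols of units.
\end{thm}

\begin{proof}
By d\'evissage we may take $r=1$. Both statements are known for local rings, respectively strict henselizations, of smooth schemes over $V$ or a field, by (E2), (E3) and \cite[Theorem 3.1]{LM}. So by Popescu's theorem we may assume that $R$ is $\cO_{X,x}$, respectively $\cO^{sh}_{X,x}$. Here $X\subset\A^m_V$ is closed, regular, integral and flat, and $x$ has characteristic $p$. We may also assume that the given class $\alpha$ is defined on $X$. Let $R'$ be the corresponding local ring, respectively strict henselization, of $\A^m_V$.

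We may assume the residue field is infinite. Indeed, suppose it is finite and $\alpha$ dies at the generic point of the closed fiber of $\A^1_R$. Then $\alpha$ dies on an open set meeting that fiber. This set contains a finite \'etale $R$-scheme of degree prime to $\ell$, so $\alpha=0$ by transfer.

By Theorem \ref{thm:lift} and Proposition \ref{prop:lci}, $f^*\alpha=\phi^*\beta$ for an lci modification $f:Y\to X$ and a map $\phi:Y\to P$. After multiplying $P$ by a projective space, $Y_R\to P_R$ is a closed immersion. It is regular of codimension $N$, since $Y_R$ is lci and $P_R$ is regular. By (\ref{eq:trace}), $\alpha=\tr_{Y_R}\beta$ over $R$.

If $j=n$ and $R$ is strictly henselian, apply Lemma \ref{lem:move}(b) with $Z=P$. It shows that $\alpha$ comes from $R'$, so $\alpha$ is a sum of symbols.

Let $j>n$. The closed fiber of $Y_R$ is connected, so after removing components we may assume $P_{\F_p}$ is irreducible. By (E2), $\beta$ vanishes on the local ring of $P$ at the generic point of $P_{\F_p}$. Hence $\beta$ lifts to $H^{j,n}_Z(P)$ for a closed $Z$ not containing that point. Each component of $\bar Z$ is either flat of relative dimension $<N$, or vertical of dimension $<N$. By Lemma \ref{lem:move}(a), $\alpha$ comes from $H^{j,n}(R')=0$.
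\end{proof}

\section{Comparison between Bloch's Complex and Sato's Complex}

\noindent\textit{Sato's complex.}
Let $X$ be regular of pure dimension $d$, flat and of finite type over $D$. Let $j:U=X[1/p]\to X$ be the inclusion, and let $\iota:Y\to X$ be the reduced complement. Put
$$\nu^{n-1}_{Y,r}=\ker\Big(\bigoplus_{y\in Y^{(0)}}i_{y*}W_r\Omega^{n-1}_{y,\log}\to\bigoplus_{y\in Y^{(1)}}i_{y*}W_r\Omega^{n-2}_{y,\log}\Big).$$
The tame symbols at the generic points of $Y$ define $\sigma:R^nj_*\mu_{p^r}^{\otimes n}\to\iota_*\nu_{Y,r}^{n-1}$. Following \cite[\S4]{sato}, define $\fT_r(n)_X$ by the triangle
\begin{equation}\label{eq:sato}
\fT_r(n)_X\to\tau_{\le n}Rj_*\mu_{p^r}^{\otimes n}\xrightarrow{\ \sigma\ }\iota_*\nu^{n-1}_{Y,r}[-n].
\end{equation}
We compare this with the localization triangle, as in \cite[\S4]{zhong}.

For $X'$ \'etale over $X$, let $\cZ(X')$ be either the Zariski hypercohomology of $\Z^c_{X'}/p^r(d-n)[-2d]$, or the motivic complex $R\Gamma(X',\Z/p^r(n))$. Let $\cD(X')$ be the cone of the cycle class map $\cZ(X')\to R\Gamma_\et(U',\mu_{p^r}^{\otimes n})$, where $U'=X'[1/p]$. For Bloch's complex this map is defined in \cite[\S12]{levine2}.

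\begin{lemma}\label{lem:D}
The presheaf $\cD$ lies in degrees $\ge n$. The presheaf $H^n\cD$ is an \'etale subsheaf of $\bigoplus_{Y^{(0)}}i_{y*}W_r\Omega^{n-1}_{y,\log}$, and $H^n_\et(U',\mu_{p^r}^{\otimes n})$ maps to it by $\pm\sigma$. For Bloch's complex, $H^n\cD=\iota_*\nu^{n-1}_{Y,r}$.
\end{lemma}

\begin{proof}
The cone of $\cZ(U')\to R\Gamma_\et(U',\mu_{p^r}^{\otimes n})$ lies in degrees $>n$. For the motivic complex this is (E4). For Bloch's complex, filter by coniveau and use Gabber's purity theorem and the Rost--Voevodsky theorem; compare \cite[Theorems 2.5 and 2.6]{zhong}.

So in degrees $\le n$, $\cD(X')$ agrees with the cone of $\cZ(X')\to\cZ(U')$. Filter this cone by coniveau, using localization or Proposition \ref{prop:purity}. By \cite{GL} and the Bloch--Gabber--Kato theorem, a point $y$ of codimension $c$ in $X'\times_XY$ contributes only the group
$$K^M_{n-1-c}(k(y))/p^r=W_r\Omega^{n-1-c}_{k(y),\log},$$
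in degree $n+c$. Hence the cone lies in degrees $\ge n$, and its $H^n$ is the kernel of a map of \'etale sheaves. The boundary map of a discrete valuation ring is the tame symbol up to sign, by its linearity over symbols of units. For Bloch's complex the next differential is the one defining $\nu^{n-1}_{Y,r}$, by \cite[Lemma 3.2]{GL} and normalization, as in \cite[Lemma 2.12]{zhong}.
\end{proof}

\begin{thm}\label{thm:sato}
For all $n\ge0$ and $r\ge1$, the map $\sigma$ is surjective, and its kernel is generated by symbols of units of $\cO_X$. There are isomorphisms
$$\fT_r(n)_X\cong\Z^c_X/p^r(d-n)[-2d]\cong\Z/p^r(n)_X^{\rm syn},$$
$$\tau_{\le n}R\epsilon_*\fT_r(n)_X\cong\Z^c_X/p^r(d-n)^{\rm Zar}[-2d].$$
\end{thm}

\begin{proof}
For either choice of $\cZ$, Theorem \ref{thm:finite} and (\ref{eq:chow}) show that its Zariski and \'etale cohomology sheaves vanish above degree $n$. So by Lemma \ref{lem:D} its \'etale sheafification sits in a triangle
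$$\cZ_\et\to\tau_{\le n}Rj_*\mu_{p^r}^{\otimes n}\xrightarrow{\pm\sigma}H^n\cD[-n],$$
with $\sigma$ mapping onto $H^n\cD$. For Bloch's complex this is (\ref{eq:sato}), which gives the first isomorphism and the surjectivity.

For the motivic complex, the triangle and Theorem \ref{thm:finite} show that $\ker\sigma$ is generated by symbols of units. By \cite[Theorem 1.8]{BM}, the syntomic complex is obtained from $\tau_{\le n}Rj_*\mu_{p^r}^{\otimes n}$ by replacing the top cohomology sheaf with the subsheaf generated by these symbols. This gives the second isomorphism.

Finally, $\cD$ lies in degrees $\ge n$ and $H^n\cD$ is an \'etale sheaf. So $\cD(X')\to R\Gamma(X',\cD_\et)$ is an isomorphism in degrees $\le n$. By the five lemma the same holds for $\cZ$. Together with the vanishing above degree $n$, this gives the last isomorphism.
\end{proof}

\noindent\textit{Integral coefficients.}

\begin{thm}\label{thm:integral}
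For every regular local ring $R$ and $j>n$, we have $H^j(R,\Z(n))=0$. If $R$ is essentially of finite type over $D$, then $CH^n(R,m)=0$ for $m<n$.
\end{thm}

\begin{proof}
The second statement follows from the first by (\ref{eq:chow}). By Popescu's theorem and (E2), we may assume that $R$ is essentially of finite type over $V$, of characteristic $(0,p)$.

For $j>n$ we have $H^j(R,\Q(n))=K_{2n-j}(R)_\Q^{(n)}=0$, since the Adams weights of $K_m$ of a local ring are at most $m$ \cite{soule}. So $H^j(R,\Z(n))$ is a torsion group. By Theorem \ref{thm:finite} it is torsion free if $j>n+1$. For $j=n+1$ we must show that $H^n(R,\Z(n))\to H^{n,n}(R)$ is surjective for every $\ell$.

The map $H^nS(n)(R)\to H^{n,n}(R)$ is bijective. For $\ell\ne p$ this is (E4). For $\ell=p$, both groups are the kernel of $\sigma$ on $H^n_\et(R[1/p],\mu_p^{\otimes n})$, by Theorem \ref{thm:sato} and Lemma \ref{lem:D}. Write $R=A/I$ with $A$ local and essentially smooth over $V$, and let $R'$ be the henselization of $A$ along $I$. By (S1), every class in $H^{n,n}(R)$ lifts to $H^{n,n}(R')$. It then lifts to an integral class, because $H^{n+1}(R',\Z(n))=0$ by (E2).
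\end{proof}

\noindent\textbf{Remark.} Regularity cannot be weakened to normality. The strict henselization of $\Z[x,y]/(xy-p^p)$ at its singular point has class group $\Z/p$. So the cycle complex of codimension $1$ modulo $p$ has a nonzero \'etale cohomology sheaf in degree $2$.

\end{document}
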